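\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\GL{\operatorname{GL}}
\def\U{\operatorname{U}}
\def\Ind{\operatorname{Ind}}
\def\ind{\operatorname{ind}}
\def\Tr{\operatorname{Tr}}
\def\ch{\operatorname{ch}}
\def\Fr{\operatorname{Fr}}
\def\val{\operatorname{val}}
\def\I{\operatorname{I}}
\def\R{\operatorname{R}}
\def\Ql{\overline{\mathbb{Q}}_{\ell}}
\def\Zl{\overline{\mathbb{Z}}_{\ell}}
\def\Fl{\overline{\mathbb{F}}_{\ell}}
\def\cB{\mathcal{B}}
\def\hB{\widehat{\mathcal{B}}}
\def\hR{\widehat{R}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\fa{\mathfrak{a}}

\begin{document}

\title{Affine Schur algebras and unipotent decomposition matrices\\ of reductive $p$-adic groups}
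\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For every type of connected reductive $p$-adic group, we construct a finitely presented algebra over $\mathbb{Z}[1/N][v^{\pm1}]$ whose specialisation at $v=q$ describes the irreducible unipotent $\ell$-adic and $\ell$-modular representations, for all $\ell\nmid pN$. We deduce that, for each $e$, the unipotent decomposition matrix is the same for all large $\ell$ and all $q$ of order $e$ modulo $\ell$.
\end{abstract}

\section{Introduction}
Let $G$ be a connected reductive group over a non-archimedean local field $F$, with residue field $\mathbb{F}_q$ of characteristic $p$, and let $\ell\neq p$ be a prime. In characteristic zero, due to Morris \cite{Mor} and Lusztig \cite{Lus}, the unipotent representations of $G$ are modules over affine Hecke algebras in which $q$ is only a parameter. In characteristic $\ell$ these algebras are too small. A parabolically induced representation can acquire cuspidal subquotients, and the Hecke algebra attached to the inducing data does not see them.

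For $\GL_n(F)$ the remedy is due to Vign\'eras \cite{Vig03}: the irreducible unipotent $\ell$-modular representations are the simple modules of an affine $q$-Schur algebra. This is the $p$-adic counterpart of a theorem of Dipper--James \cite{DJ} for $\GL_n(\mathbb{F}_q)$. For other finite reductive groups, Geck--Hiss \cite{GH} conjectured that the unipotent decomposition matrix depends, for large $\ell$, only on the order $e$ of $q$ modulo $\ell$. Recently Eteve \cite{EtGen} has constructed a generic form of the unipotent representations of finite reductive groups, by making the Frobenius generic on Soergel bimodules.

For $p$-adic groups there is evidence in rank one. Kurinczuk \cite[\S6.5]{Kur} showed that, for unramified $\U(2,1)$ with $p$ odd and $\ell>3$, the principal series containing the trivial representation has length six if $e=2$, three if $e=6$, and two otherwise. For general $G$, as far as we know, it has remained open whether there is an analogue of Vign\'eras' algebra which sees all irreducible unipotent representations, and whether the decomposition numbers are generic. Zhu \cite{Zhu} relates the derived category of unipotent representations to coherent sheaves on a stack of Langlands parameters, but this does not locate the irreducible representations. In this paper, we answer both questions for every $G$.

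We attach to $G$ a combinatorial \emph{type} (Section \ref{parahoric}). For example, the split groups with a given root datum, over all local fields, have the same type. We let $\mathfrak{U}_{\Zl}(G)$ denote the category of level zero $\Zl$-representations whose parahoric restrictions factor through the unipotent quotients of the finite group algebras. It is closed under subquotients, and it contains every irreducible unipotent $\ell$-adic or $\ell$-modular representation (Lemma \ref{strict}).

\begin{theorem}[Theorem \ref{main}]
For each type there exist an integer $N$ and a finitely presented $\mathbb{Z}[1/N][v^{\pm1}]$-algebra $\cS$ with the following property. For every $G$ of this type and every $\ell\nmid pN$, the category $\mathfrak{U}_{\Zl}(G)$ is equivalent to the category of modules over $\cS\otimes_{v\mapsto q}\Zl$, compatibly with reduction modulo-$\ell$.
\end{theorem}

In particular, the classification of the irreducible unipotent $\ell$-modular representations depends only on the type and on $q$ modulo $\ell$, even when $p$ varies.

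The \emph{unipotent decomposition matrix} of $G$ has a row for each integral irreducible unipotent $\ell$-adic representation and a column for each irreducible unipotent $\ell$-modular representation. It is infinite in general.

\begin{theorem}[Theorem \ref{generic}]
Fix a type and an integer $e\geqslant1$. There exists $\ell_0$ such that, up to reindexing rows and columns, the unipotent decomposition matrix is the same for all $G$ of this type and all $\ell>\ell_0$ modulo which $q$ has order $e$.
\end{theorem}

Only finitely many $e$ occur for the primes which divide the order of a reductive quotient of a parahoric subgroup, so a single $\ell_0$ serves for all these primes. We also show that the pattern found for $\U(2,1)$ persists in every rank.

\begin{theorem}[{see Theorem \ref{principal} for more details}]
Let $G$ be unramified with Borel subgroup $B$, and fix $e$. For large $\ell$, the length of $C^\infty(B\backslash G,\Fl)$, the number of its cuspidal subquotients, and the multiplicities in the layers of its socle filtration depend only on $e$ and on the root datum with its Frobenius action.
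\end{theorem}

We do not make $N$ or $\ell_0$ explicit. Also, $\mathfrak{U}_{\Zl}(G)$ is not closed under extensions in general, so we do not describe entire blocks.

Our strategy comes from Kurinczuk \cite{Kur}. He supplements the Hecke algebra by the restriction functors attached to all the vertices of a chamber. These functors are exact, together they detect every subquotient, and they take parabolic induction to induction in finite groups. We use the same functors, but we also keep the maps between them. By a theorem of Wang and Lanard, this determines the representation. The idea of gluing equivalences for finite groups along the building is due to Dat \cite{Dat}, who used it for $\GL_n$.

Firstly, we describe the unipotent quotient of each finite group algebra by a generic algebra $\cS_J$ (Theorem \ref{finite}). This rests on Eteve's work on categorical traces \cite{EtFree,EtJor,EtTilt}. It is a version of the construction of \cite{EtGen} and we claim no novelty for it, but we prove the form that we need.

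Secondly, we glue these descriptions. They depend on choices, and gluing requires a cocycle condition along chains of facets and under the stabiliser of the chamber. The main point of the paper is that, on the unipotent quotients, the descriptions are related by canonical isomorphisms (Theorem \ref{coherent}). The choices are governed by Amitsur cohomology, and the ambiguity which remains is a central unipotent element of a semisimple algebra.

Finally, we use parahoric restriction of induced representations to bound the simple modules independently of $q$ and $\ell$. Our questions then become first order statements about the valued field $\Ql$ and the element $q$, to which Robinson's elimination of quantifiers applies.

\section{Notation}

\subsection{Finite reductive groups}\label{finitenot}
Let $H$ be the group of points of a connected reductive group $\mathbf{H}$ over $\mathbb{F}_q$. Let $e_H\in\Ql H$ be the sum of the central idempotents of the unipotent characters. We call a $\Zl H$-module \emph{strictly unipotent} if the action factors through $\Zl He_H$. Equivalently, it is a quotient of a direct sum of lattices in unipotent representations. A block is \emph{unipotent} if it contains a unipotent character.

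Harish-Chandra induction and restriction are exact. They respect the division of characters into unipotent and non-unipotent ones and, by Brou\'e--Michel \cite{BM}, the same division of blocks. Hence they preserve strictly unipotent modules. If $\ell$ does not divide the order of the Weyl group then, due to Geck \cite{Geck}, the unipotent characters form a basic set for the unipotent blocks. In this case every simple $\Fl H$-module in a unipotent block is strictly unipotent.

\subsection{Parahoric subgroups}\label{parahoric}
We use Kaletha--Prasad \cite{KP} for Bruhat--Tits theory. Let $\breve F$ be the completed maximal unramified extension of $F$. Let $\mathbf{S}$ be a maximal $\breve F$-split torus which is defined over $F$ and contains a maximal $F$-split torus. Fix a Frobenius stable alcove in its apartment, with set of walls $\Delta$. The faces of the corresponding chamber of the reduced building of $G$ are indexed by the set $\cJ$ of Frobenius stable $J\subseteq\Delta$ which generate a finite reflection group $W_J$. The set $\cJ$ is closed under intersection.

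For $J\in\cJ$, let $K_J$ be the parahoric subgroup and $K_J^+$ its pro-unipotent radical; thus $K_\emptyset$ is an Iwahori subgroup. The quotient $G_J=K_J/K_J^+$ is the group of points of a connected reductive group $\mathbf{G}_J$ over $\mathbb{F}_q$, with Weyl group $W_J$ and a rational Borel subgroup $\mathbf{B}_J=\mathbf{T}\mathbf{U}_J$. The torus $\mathbf{T}$ does not depend on $J$. Let $Y$ be its cocharacter lattice. The Frobenius endomorphism $\Fr$ acts on $Y$ as $q\phi$ with $\phi$ of finite order. We also write $\phi$ for the corresponding permutation of $\Delta$.

Let $\cN$ be the group of elements of $G$ which normalise $\mathbf{S}$ and stabilise the alcove, and let $\cN_0=\cN\cap K_\emptyset$. The image of $\cN_0$ in $G_J$ is $T$, and $\Omega=\cN/\cN_0$ is a finitely generated abelian group. It acts on $Y$ and $\Delta$, commuting with $\phi$. Let $G'$ be the subgroup generated by the parahoric subgroups. The closed chamber is a strict fundamental domain for $G'$, with stabilisers $K_J$. We have $G=G'\cN$ and $G'\cap\cN=\cN_0$.

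An \emph{arrow} $f:J'\to J$ is an element $n\in\cN$ with $nJ'\subseteq J$. Conjugation by $n$ identifies $\mathbf{G}_{J'}$ with a standard Levi subgroup of $\mathbf{G}_J$. We write $i_f$ for the resulting Harish-Chandra induction from $G_{J'}$ to $G_J$, and $r_f$ for its right adjoint. An arrow is \emph{inner} if $J'=J$ and $n\in\cN_0$.

The \emph{type} of $G$ is the isomorphism class of the following data:
\begin{enumerate}
\item the lattice $Y$, the roots and coroots indexed by $\Delta$, and the actions of $\phi$ and of the group $\Omega$;
\item the absolute based root datum of $G$, with the images of the Galois and inertia groups in its automorphism group.
\end{enumerate}
We fix a type, and \emph{bounded} means bounded in terms of it. The groups $W_J$, the group $\Omega$ and $\phi$ generate a finite subgroup $\Gamma$ of $\GL(Y)$.

\subsection{Reduction modulo-$\ell$}
All representations of $G$ are smooth. For a $\Zl$-representation $\pi$, the \emph{parahoric restriction} $\pi_J=\pi^{K_J^+}$ is a representation of $G_J$, and it is exact in $\pi$. We say that $\pi$ has \emph{level zero} if it is generated by the $\pi_J$. This property passes to subquotients.

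An irreducible $\ell$-adic (resp.\ $\ell$-modular) representation $\pi$ is \emph{unipotent} if some $\pi_J$ has a constituent which is unipotent (resp.\ lies in a unipotent block). An $\ell$-adic representation $\pi$ of finite length is \emph{integral} if it has an admissible stable lattice. By Vign\'eras \cite{Vig04}, the semisimplified reduction $r_\ell(\pi)$ is then independent of the lattice. The entries of the decomposition matrix are the multiplicities in $r_\ell(\pi)$.

\section{The affine Schur algebra}

\subsection{Twisted traces}
Let $\cB$ be a strict monoidal linear category with a strict monoidal automorphism $\Psi$. We write $xy$ for the product of objects and $\emptyset$ for the unit. Let $\Tr(\cB)$ be the linear category obtained from $\cB$ by freely adjoining isomorphisms $\rho_{x,y}:xy\to y\Psi(x)$, natural in $x$ and $y$, subject to
\begin{equation}\label{cocycle}
\rho_{xx',y}=\rho_{x',y\Psi(x)}\circ\rho_{x,x'y}.
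\end{equation}
Note that $\rho_{\emptyset,y}=1$. A linear functor on $\Tr(\cB)$ is called a \emph{trace functor} on $\cB$. When duals exist, $\Tr(\cB)$ is the twisted horizontal trace of Beliakova--Putyra--Wehrli \cite{BPW}, who also introduced the twist by a grading that we use below.

\begin{lemma}\label{span}
Suppose every object $x$ has a two-sided dual $x^\vee$. Put $r_{x,y}=\rho_{x,x^\vee y}\circ(\mathrm{coev}_x\otimes1_y)$. Then every morphism of $\Tr(\cB)$ with source $y$ is a sum of morphisms $g\circ r_{x,y}$ with $g$ in $\cB$. If every object is a summand of a finite sum of objects of a set $\cW$, then we may take $x\in\cW$.
\end{lemma}

\begin{proof}
The morphism $r_{x,y}$ is natural in $y$. Naturality and \eqref{cocycle} give $r_{x',x^\vee y\Psi(x)}\circ r_{x,y}=r_{xx',y}$. Hence the sums in question form a subcategory containing $\cB$. Every $h:y\to xy'$ in $\cB$ has the form $(1_x\otimes h')(\mathrm{coev}_x\otimes1_y)$. Thus the subcategory contains $\rho_{x,y'}\circ h=(h'\otimes1)\circ r_{x,y}$, and in particular $\rho_{x,y'}$. For the evaluation $\mathrm{ev}:xx^\vee\to\emptyset$, the same rules give
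\[(1\otimes\Psi(\mathrm{ev}))\circ r_{x^\vee,y\Psi(x)}\circ\rho_{x,y}=(\mathrm{ev}\otimes1_{xy})\circ(1_x\otimes\mathrm{coev}_{x^\vee}\otimes1_y)=1.\]
So it also contains $\rho_{x,y}^{-1}$. For the last assertion, write $1_x=\sum b_ia_i$ with $a_i:x\to x_i$ and $x_i\in\cW$. Then $\rho_{x,y}=\sum(1\otimes\Psi(b_i))\rho_{x_i,y}(a_i\otimes1)$.
\end{proof}

\subsection{Bott--Samelson bimodules}
Let $N$ be a multiple of $|\Gamma|!$, to be enlarged below, and let $A=\mathbb{Z}[1/N][v^{\pm1}]$. Let $R$ be the symmetric algebra of $Y\otimes A$. For a word $x=(s_1,\dots,s_r)$ in $J$, put
\[B(x)=R\otimes_{R^{s_1}}R\otimes\cdots\otimes_{R^{s_r}}R.\]
Let $\cB_J$ be the monoidal category whose objects are the words in $J$ and whose morphisms are the bimodule maps $B(x)\to B(y)$. Let $\fa_J\subset R^{W_J}$ be the ideal of invariants without constant term. We use two known facts.
\begin{enumerate}
\item[(B1)] By Demazure \cite{Dem}, $R$ is a free Frobenius extension of $R^{W_J}$. Its Frobenius form is the Demazure operator $\partial_{w_J}$ of the longest element, and $R/\fa_JR$ vanishes in degrees greater than the length $l(w_J)$. The case of one reflection shows that the reversed word is a two-sided dual of $x$.
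\item[(B2)] By Soergel \cite[\S\S5--6]{Soe}, the following hold after tensoring with $\mathbb{Q}$. Each $B(x)$ is a summand of a finite sum of bimodules $B(y)$ with $y$ reduced. The submodule $\Hom(R,B(x))$ is the bottom step of a filtration of $B(x)$ with subquotients free over $R$.
\end{enumerate}
The automorphism $\lambda\mapsto v\phi(\lambda)$ of $Y\otimes A$ extends to $R$. Applying it to every tensor factor defines a strict monoidal automorphism $\Psi$ of $\cB_J$. Let $\cW_J$ be the finite set of reduced words in $J$, and define
\[\cS_J=\Big(\bigoplus_{x,y\in\cW_J}\Hom_{\Tr(\cB_J)}(x,y)\Big)\Big/(A\text{-torsion}).\]

\begin{lemma}\label{free}
After enlarging $N$, the following hold for all $J\in\cJ$.
\begin{enumerate}
\item Every word is a summand of a finite sum of words in $\cW_J$.
\item The morphism spaces of $\Tr(\cB_J)/\fa_J$ are finitely generated over $A$.
\item A homogeneous element of $\fa_J$ of degree $m$ is killed in $\Tr(\cB_J)$ by $v^{m|\Gamma|}-1$.
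\item The algebra $\cS_J$ is free of finite rank over $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (B2), we can enlarge $N$ so that the first assertion holds for the finitely many words of length at most $l(w_J)+1$. It follows for all words by induction on the length. The second assertion follows by Lemma \ref{span}, since the morphism spaces of $\cB_J$ are finite over $R^{W_J}$.

An invariant $z$ acts in the same way on every tensor factor. Naturality of $\rho_{x,y}$ in $y$ shows that $z$ is central in $\Tr(\cB_J)$. Naturality in $x$ shows that $z=\Psi(z)$ there. Iterating gives the third assertion. Hence $\cS_J$ is finitely generated and torsion free. It becomes free over the principal ideal domain $\mathbb{Q}[v^{\pm1}]$, and therefore after inverting one more integer.
\end{proof}

\subsection{The algebra $\cS$}
An arrow $f:J'\to J$ acts on $Y$ and on words through its class in $\Omega$. This gives a strict monoidal functor $\cB_{J'}\to\cB_J$ commuting with $\Psi$, and hence a non-unital homomorphism $f:\cS_{J'}\to\cS_J$.

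Let $\cS'$ be the $A$-algebra generated by the algebras $\cS_J$, subject to two relations. For $J'\subseteq J$, an element of $\cS_{J'}$ equals its image in $\cS_J$. The identities $1_x$ of the words $x\in\bigcup_J\cW_J$ are orthogonal idempotents with sum $1$. The \emph{affine Schur algebra} of our type is
\[\cS=\cS'\rtimes\Omega.\]
It is finitely presented by Lemma \ref{free}. We write $1_J$ for the identity of $\cS_J$. The \emph{dimension vector} of a right module $E$ over a field is the family $(\dim E1_x)_x$.

From now on $\ell\nmid pN$, and $\Zl$ is an $A$-algebra through $v\mapsto q$.

\section{Unipotent representations of the reductive quotients}

\subsection{The Hecke category}\label{hecke}
Fix an isomorphism $\mathbb{Z}_\ell(1)\simeq\mathbb{Z}_\ell$. Let $\hR=\Zl\otimes_{\mathbb{Z}_\ell}\mathbb{Z}_\ell[[Y\otimes\mathbb{Z}_\ell]]$, with augmentation ideal $\mathfrak{i}$. Since $\ell>|\Gamma|$, the logarithm defines a $\Gamma$-equivariant additive map $Y\to\mathfrak{i}/\mathfrak{i}^{|\Gamma|+1}$. By averaging, we lift it to a $\Gamma$-equivariant map $Y\to\mathfrak{i}$ defined over $\mathbb{Z}_\ell$, which we fix for all $J$. This gives coordinates on $\hR$ in which $\Gamma$ acts linearly, and a homomorphism $R\to\hR$.

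Define $\hB_J$ like $\cB_J$, with $\hR$ in place of $R$. Let $\widehat\Psi$ be its automorphism induced by the automorphism $q\phi$ of the group $Y\otimes\mathbb{Z}_\ell$. The morphism spaces of $\cB_J$ come from $\mathbb{Z}[1/N]$. Flat base change therefore shows that the functor $\cB_J\to\hB_J$ induces
\begin{equation}\label{modA}
(\cB_J/\fa_J)\otimes_A\Zl\simeq\hB_J/\fa_J.
\end{equation}
By (B1), we have
\begin{equation}\label{nil}
\mathfrak{i}^{|\Gamma|}\subseteq\fa_J\hR\subseteq\mathfrak{i}.
\end{equation}

Let $\cH_J$ be the unipotent free monodromic Hecke category of $\mathbf{G}_J$ with coefficients in $\Zl$. Its objects are sheaves on $\mathbf{U}_J\backslash\mathbf{G}_J/\mathbf{U}_J$ or, equivalently, $\mathbf{G}_J$-equivariant kernels on $(\mathbf{G}_J/\mathbf{U}_J)^2$. It has standard objects $\Delta_w$ and tilting objects $T_w$, and monodromy identifies the endomorphism ring of its unit with $\hR$. The monoidal automorphism $\Phi=\Fr_*$ takes $T_s$ to $T_{\phi(s)}$ and acts on $\hR$ as $\widehat\Psi$ does.

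Up to a shift depending only on $\dim\mathbf{T}$, let $\ch(X)$ be the compactly supported cohomology of the sheaf $a\mapsto X(a,\Fr a)$ on $\mathbf{G}_J/\mathbf{U}_J$. It is a complex of $\Zl G_J$-modules. The complex $\ch(X*X')$ is computed by $X(a,b)\otimes X'(b,\Fr a)$, and the map $(a,b)\mapsto(b,\Fr a)$ gives isomorphisms $\ch(X*X')\simeq\ch(X'*\Phi X)$.

\begin{thm}[{Eteve \cite{EtFree}, \cite[\S\S1.1--1.3]{EtJor}, \cite[\S1.2]{EtTilt}}]\label{eteve}~
\begin{enumerate}
\item There is a fully faithful monoidal functor $\Theta:\hB_J\to\cH_J$ which is the identity on $\hR$ and satisfies $\Theta(s)\simeq T_s$. The $\Theta(x)$ are compact generators of $\cH_J$, and the derived morphisms between them lie in degree zero. The multiplicity of $\Delta_w$ in a standard filtration of $\Theta(s_1,\dots,s_r)$ is the coefficient of $w$ in $(1+s_1)\cdots(1+s_r)$.
\item The functor $\ch$ identifies the categorical trace of $\Phi$ on $\cH_J$ with the derived category of the sum of the unipotent blocks of $\Zl G_J$.
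\item The complex $\ch(\Delta_w)[-l(w)]$ is the compactly supported cohomology of the Deligne--Lusztig $\mathbf{T}^{w\Fr}$-cover attached to $w$, cut by the principal block of $\mathbf{T}^{w\Fr}$. Monodromy acts on it through this finite torus.
\item Each $\ch(\Theta(x))$ is a finitely generated projective module in degree zero.
\end{enumerate}
\end{thm}

The first part builds on Bezrukavnikov--Yun \cite{BY} and Bezrukavnikov--Riche \cite{BR}. It requires that $\ell$ is not a torsion prime of the dual group, which holds as $\ell>|\Gamma|$. The second and fourth parts were found independently by Zhu \cite{Zhu}.

Let $f:J'\to J$ be an arrow and $\mathbf{Q}$ the corresponding standard parabolic subgroup of $\mathbf{G}_J$. Then $f$ gives a monoidal equivalence $f_*$ from $\cH_{J'}$ to the category of objects of $\cH_J$ supported on $\mathbf{Q}$. It commutes with $\Phi$, takes $T_s$ to $T_{f(s)}$, and acts on $\hR$ through the action of $f$ on $Y$. If $X$ and $X'$ are supported on $\mathbf{Q}$, then $X(a,b)\otimes X'(b,\Fr a)$ vanishes unless $a$, $b$ and $\Fr a$ have the same image in $\mathbf{G}_J/\mathbf{Q}$. This image is then a rational point. So the construction of $\ch$ and of its trace isomorphisms is the direct sum, over $G_J/Q$, of the same construction for the Levi subgroup. We obtain isomorphisms of trace functors
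\begin{equation}\label{levi}
i_f\circ\ch\simeq\ch\circ f_*,
\end{equation}
compatible with composition of arrows (\emph{cf.} \cite[\S1.3]{EtJor}).

\subsection{Realisations}
Fix $J$. Let $C=\hR^{W_J}$ and $\Xi=\hR\otimes_C\hR$, and write $\hR^{\otimes n}$ for tensor powers over $C$. Let $\hB_J^{\oplus}$ be the category of summands of finite sums of the bimodules in $\hB_J$. Its objects are $\Xi$-modules. Functors and natural transformations on $\hB_J$ extend uniquely to $\hB_J^\oplus$.

\begin{lemma}\label{amitsur}~
\begin{enumerate}
\item Every natural automorphism of the $n$-fold product functor of $\hB_J$ is multiplication by a unique unit of $\hR^{\otimes(n+1)}$.
\item Every monoidal automorphism of the identity functor is $m\mapsto rmr^{-1}$ for some $r\in\hR^\times$.
\item Any two functors $\Theta$ as in Theorem \ref{eteve} are monoidally isomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
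We first show that $\Xi$ belongs to $\hB_J^\oplus$. Let $B$ be the bimodule of a reduced word $(s_1,\dots,s_r)$ for $w_J$. Map $\Xi$ to $B$ by sending $1\otimes1$ to $1\otimes\cdots\otimes1$. The right linear form
\[a_0\otimes\cdots\otimes a_r\longmapsto\partial_{s_r}(\cdots\partial_{s_2}(\partial_{s_1}(a_0)a_1)\cdots a_{r-1})a_r\]
on $B$ restricts to the form $a\otimes b\mapsto\partial_{w_J}(a)b$ on $\Xi$, which is a Frobenius form by (B1). It therefore defines a $\Xi$-linear retraction $B\to\Hom_{\hR}(\Xi,\hR)\simeq\Xi$. Write $B=\Xi\oplus B'$.

Any tensor $m_1\otimes\cdots\otimes m_n$ is the image of $1\in\Xi\otimes_{\hR}\cdots\otimes_{\hR}\Xi=\hR^{\otimes(n+1)}$ under a product of morphisms. This proves the first part.

The rings $C$ and $\hR^{\otimes n}$ are strictly henselian local rings, so their higher flat cohomology with values in $\mathbb{G}_m$ vanishes. Apply the \v{C}ech spectral sequence to the finite flat cover $C\to\hR$. It shows that the Amitsur complex $(\hR^{\otimes(\bullet+1)})^\times$ is exact in positive degrees. A monoidal automorphism of the identity is a $1$-cocycle, hence equals $r\otimes r^{-1}$. This proves the second part.

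Two functors $\Theta$ differ by a monoidal autoequivalence $E$ of $\hB_J^\oplus$ which is the identity on $\hR$ and fixes each word up to isomorphism. In particular $E$ is $\Xi$-linear. Over the fraction field of $\hR$, the algebra $\Xi$ becomes a product of fields indexed by $W_J$, and the factor indexed by $w_J$ occurs exactly once in $B$. Thus $B'$ is not a faithful $\Xi$-module. Now $E(\Xi)$ is a faithful summand of $\Xi\oplus B'$ with local endomorphism ring, so $E(\Xi)\simeq\Xi$. Consequently
\[E(M)\simeq\Hom(E(\Xi),E(M))=\Hom(\Xi,M)=M,\]
naturally in $M$. We may thus assume that $E$ is the identity functor. By the first part, its monoidal structure is an Amitsur $2$-cocycle. This is a coboundary, which proves the third part.
\end{proof}

A \emph{realisation} is a functor $\Theta$ as in Theorem \ref{eteve} together with a monoidal isomorphism $\gamma:\Phi\Theta\simeq\Theta\widehat\Psi$. Realisations exist, by Lemma \ref{amitsur} applied to $\Theta$ and $\Phi\Theta\widehat\Psi^{-1}$. A realisation makes $P=\ch\circ\,\Theta$ a functor from $\Tr(\hB_J)$ to projective $\Zl G_J$-modules.

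\begin{lemma}\label{compare}
Let $(\Theta,\gamma)$ and $(\Theta',\gamma')$ be realisations. There is an isomorphism of functors $\eta:\Theta\to\Theta'$, not necessarily monoidal, such that $\ch(\eta):P\to P'$ is an isomorphism of functors on $\Tr(\hB_J)$.
\end{lemma}

\begin{proof}
By Lemma \ref{amitsur}, we may assume that $\Theta=\Theta'$ and that $\gamma$ and $\gamma'$ differ by conjugation by some $r\in\hR^\times$. Then $P'$ agrees with $P$ on $\hB_J$, and
\[P'(\rho_{x,y})=P(r_{\mathrm{right}}^{-1}\circ r_{\mathrm{mid}}\circ\rho_{x,y}).\]
Here the subscript shows where $r$ multiplies $y\Psi(x)$. Naturality of $\rho_{x,y}$ in $y$ gives $r_{\mathrm{mid}}\circ\rho_{x,y}=\rho_{x,y}\circ r_{\mathrm{right}}$. Hence we can take $\eta$ to be right multiplication by $r^{-1}$.
\end{proof}

\subsection{Specialisation}
Choose a realisation $(\Theta_J,\gamma_J)$ for each $J$. Let $\I_J(x)=e_{G_J}P(x)$ be the image of $P(x)$ in the unipotent part of $P(x)\otimes\Ql$. Then $\I_J$ is a functor on $\Tr(\hB_J)$, and $\I_J(\emptyset)=\Zl[G_J/B_J]$.

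\begin{lemma}\label{faithful}
The functor $P$ is fully faithful on $\Tr(\hB_J)$. The functor $\I_J$ is full, and it induces a fully faithful functor on $(\Tr(\hB_J)/\fa_J)\otimes\Ql$.
\end{lemma}

\begin{proof}
The categorical trace is the colimit of the twisted cyclic bar complex $\cH_J^{\otimes(\bullet+1)}$. Hence the continuous linear functors from the trace to $D(\Zl)$ form the limit of the categories of such functors on the $\cH_J^{\otimes(n+1)}$. Consider those which send every $\Theta(x)$ to a complex in degree zero. Their components send all tuples of words to degree zero.

The morphism spaces of $\hB_J$ are flat over $\Zl$. So, by the first part of Theorem \ref{eteve}, the functors on $\cH_J^{\otimes(n+1)}$ with this property form the ordinary category of multilinear functors from $\hB_J^{\,n+1}$ to $\Zl$-modules. An object of the limit of these ordinary categories is a functor on $\hB_J$ together with natural isomorphisms $\rho_{x,y}$ satisfying \eqref{cocycle}. It is thus a linear functor on $\Tr(\hB_J)$.

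By the second and fourth parts of Theorem \ref{eteve}, the same category is that of right modules $V$ in the unipotent blocks, with $V$ corresponding to $V\otimes_{G_J}P(-)$. Compute the natural transformations from evaluation at $x$ to evaluation at $y$ in both descriptions. We obtain $\Hom_{\Tr(\hB_J)}(x,y)=\Hom_{G_J}(P(x),P(y))$.

It follows that $C$ acts on the $P(x)$ through the centre of the unipotent blocks. The same central elements give its action on $\ch(\Delta_w)$, since $\Delta_w$ is a finite complex of tilting objects. An irreducible character in these blocks occurs in the $\theta$-isotypic part of the cohomology of some $\ch(\Delta_w)$. Here $\theta$ is a character of $\mathbf{T}^{w\Fr}$ of $\ell$-power order, which we view as a homomorphism $\hR\to\Ql$. The character is unipotent if and only if $\theta=1$. By \eqref{nil}, this holds if and only if $\theta(\fa_J)=0$. Thus, over $\Ql$, dividing by $\fa_J$ is the same as multiplying by $e_{G_J}$. Lastly, $\I_J$ is full because the $P(x)$ are projective.
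\end{proof}

\begin{thm}\label{finite}
The composite of $\cB_J\to\hB_J$ with $\I_J$, together with the images of the $\rho_{x,y}$, is a trace functor on $\cB_J$. It induces an isomorphism
\[\cS_J\otimes_A\Zl\simeq\End_{G_J}\Big(\bigoplus_{x\in\cW_J}\I_J(x)\Big).\]
Moreover, $\R_J(V)=\bigoplus_{x\in\cW_J}\Hom_{G_J}(\I_J(x),V)$ defines an equivalence from strictly unipotent $\Zl G_J$-modules to right $\cS_J\otimes_A\Zl$-modules.
\end{thm}

\begin{proof}
By (B2), the map $\Hom(R,B(x))\to B(x)$ remains injective modulo $\fa_J$ over $\mathbb{Q}$. By duality and \eqref{modA}, the category $(\hB_J/\fa_J)\otimes\Ql$ therefore acts faithfully on the bimodules $B(x)/\fa_JB(x)\otimes_A\Ql$. We have $\log[q\phi(\lambda)]=q\log[\phi(\lambda)]$ for $\lambda\in Y$. So, by \eqref{nil}, $\widehat\Psi$ and the specialisation of $\Psi$ agree on $\hR/\fa_J\hR$. Hence they agree on these bimodules, and so on $(\hB_J/\fa_J)\otimes\Ql$.

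The $\I_J(x)$ are torsion free and killed by $\fa_J$, so we get a trace functor on $\cB_J$. By \eqref{modA} and Lemma \ref{faithful}, the map
\begin{equation}\label{spec}
\Hom_{\Tr(\cB_J)}(x,y)\otimes_A\Zl\longrightarrow\Hom_{G_J}(\I_J(x),\I_J(y))
\end{equation}
is surjective. By Lemma \ref{free}, $\fa_J$ acts by zero on its source after tensoring with $\Ql$. Both sides then become morphism spaces in the trace of $(\hB_J/\fa_J)\otimes\Ql$. Thus the kernel of \eqref{spec} is the torsion submodule.

For $x=(s_1,\dots,s_r)$, write $\prod_i(1+s_i)=\sum_w m_ww$. By Theorem \ref{eteve}, the character of $\I_J(x)$ is
\begin{equation}\label{char}
\sum_w(-1)^{l(w)}m_wR_w,
\end{equation}
where $R_w$ is the unipotent Deligne--Lusztig character. By the orthogonality relations \cite[Theorem 6.8]{DL}, the rank of the target of \eqref{spec} does not depend on $q$. The argument so far uses only the finite reductive group $\mathbf{G}_J$, and such a group exists for every prime power $q$. So the finitely generated $A$-module $\Hom_{\Tr(\cB_J)}(x,y)/\fa_J$ has the same fibre dimension at all the characteristic zero points $v=q$. This dimension must be its generic rank, which is the rank of $1_y\cS_J1_x$. Therefore the free module $1_y\cS_J1_x\otimes_A\Zl$ is also the quotient of the source of \eqref{spec} by its torsion. This gives the isomorphism.

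By Theorem \ref{eteve} and Lemma \ref{free}, $\bigoplus_{x\in\cW_J}P(x)$ is a progenerator of the unipotent blocks. So $\bigoplus_{x\in\cW_J}\I_J(x)$ is a progenerator over $\Zl G_Je_{G_J}$, and Morita theory finishes the proof.
\end{proof}

\subsection{Compatibility with arrows}
We have imposed no relation between the realisations for different $J$. The next theorem shows that none is needed.

\begin{thm}\label{coherent}
There are isomorphisms $c_f:i_f\circ\I_{J'}\to\I_J\circ f$ of functors on $\Tr(\cB_{J'})$, one for each arrow $f:J'\to J$, such that:
\begin{enumerate}
\item on the empty word, $c_f$ is the natural isomorphism $i_f\Zl[G_{J'}/B_{J'}]\simeq\Zl[G_J/B_J]$;
\item $c_{gf}=c_g\circ i_g(c_f)$ for composable arrows $f$ and $g$;
\item if $f$ is inner, given by $n\in\cN_0$, then $c_f$ is the action of $n$.
\end{enumerate}
\end{thm}

\begin{proof}
The map $R\to\hR$ is $\Gamma$-equivariant, so it is enough to work on $\Tr(\hB_{J'})$. Call an isomorphism $i_f\circ\I_{J'}\to\I_J\circ f$ of functors on $\Tr(\hB_{J'})$ \emph{geometric} if it is induced by \eqref{levi} followed by $\ch(\eta)$, for some isomorphism $\eta:f_*\Theta_{J'}\to\Theta_Jf$ of functors on $\hB_{J'}$.

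The functor $\Theta_Jf$ takes values in the essential image of $f_*$. Together with $\gamma_J$, it therefore defines a second realisation for $J'$. By Lemma \ref{compare}, a geometric isomorphism exists.

We claim that it is unique up to a scalar. By Lemma \ref{amitsur}, two choices of $\eta$ differ by a unit $u$ of the ring $\Xi$ attached to $J'$. If both give geometric isomorphisms then, as $i_f$ is faithful, $u$ defines an automorphism of the functor $\I_{J'}$ on $\Tr(\hB_{J'})$. This functor is full. So $u$ is central in the semisimple algebra $\End_{G_{J'}}(\bigoplus_x\I_{J'}(x)\otimes\Ql)$, for any finite set of words $x$. Let $u_0\in\Zl^\times$ be the augmentation of $u$. By \eqref{nil}, $u-u_0$ is nilpotent modulo $\fa_{J'}$, and $\fa_{J'}$ kills $\I_{J'}$. A central nilpotent element of a semisimple algebra is zero. Hence $u$ acts by $u_0$, as claimed.

On the empty word, a geometric isomorphism is induced from an automorphism of the trivial $\Zl T$-module. It is thus a unit multiple of the natural map. We let $c_f$ be the unique geometric isomorphism with the first property. The isomorphisms \eqref{levi} are compatible with composition, so $c_g\circ i_g(c_f)$ is geometric. The second property follows by uniqueness.

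Let $f$ be inner, and let $t\in T$ be the image of $n$. The action of $t$ is an isomorphism of functors on $\Tr(\hB_J)$ with the first property, so it remains to show that it is geometric. In this case \eqref{levi} is induced by the map $a\mapsto tat^{-1}$ of $\mathbf{G}_J/\mathbf{U}_J$. It is the action of $t$ followed by the isomorphism $\tau_t:\ch(X)\to\ch(f_*X)$ given by right translation.

Right translation is defined for every $t'\in\mathbf{T}$. It gives kernels $X_{t'}$ and isomorphisms $\tau_{t'}:\ch(X)\to\ch(X_{t'})$, which trivialise the family $\ch(X_{t'})$ over the connected group $\mathbf{T}$. So $\tau_t$ is parallel transport along any path from $1$ to $t$. As $X$ is monodromic, such a path gives an isomorphism $X\to X_t=f_*X$, natural in $X$, which induces this parallel transport. Taking $\eta$ to be its inverse shows that the action of $t$ is geometric.
\end{proof}

\section{Unipotent representations of $G$}

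\subsection{Parahoric restriction}
A \emph{diagram} is a family of $\Zl G_J$-modules $V_J$, for $J\in\cJ$, with an isomorphism $\theta_f:V_{J'}\to r_f(V_J)$ for each arrow $f:J'\to J$. We require that the $\theta_f$ are compatible with composition, and that $\theta_f$ is the action of $n$ when $f$ is the inner arrow given by $n$. The parahoric restrictions of a representation form a diagram, the $\theta_f$ being given by the action of $\cN$.

\begin{thm}[{Wang \cite{Wang} for $\GL_n$, Lanard \cite{Lan}}]\label{diagrams}
Parahoric restriction is an equivalence from level zero $\Zl$-representations of $G$ to diagrams.
\end{thm}

In \cite{Lan} the target is a category of $G$-equivariant coefficient systems on the building. In these systems the pro-unipotent radical of each facet acts trivially on the module at that facet, and each transition map is an isomorphism onto the invariants of this radical. By Section \ref{parahoric}, restriction to the closed chamber identifies such systems with diagrams.

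We call a representation $\pi$ of $G$ \emph{strictly unipotent} if it has level zero and every $\pi_J$ is strictly unipotent. For a $\Zl$-algebra $\Lambda$, let $\mathfrak{U}_\Lambda(G)$ be the category of strictly unipotent $\Lambda$-representations.

\begin{lemma}\label{strict}
An irreducible $\ell$-adic or $\ell$-modular representation is unipotent if and only if it is strictly unipotent.
\end{lemma}

\begin{proof}
Let $\pi$ be unipotent. By Section \ref{finitenot}, some $\pi_J$ has a strictly unipotent irreducible subrepresentation $\sigma$. Then $\pi$ is a quotient of $\ind_{K_J}^G(\sigma)$. We apply the Mackey formula of Vign\'eras \cite{Vig01} (see also \cite[\S4.2]{Kur}). It expresses each parahoric restriction of $\ind_{K_J}^G(\sigma)$ as a direct sum of modules obtained from $\sigma$ by a Harish-Chandra restriction, a conjugation and a Harish-Chandra induction. These modules are strictly unipotent, hence so is $\pi$. The converse is clear.
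\end{proof}

\subsection{The equivalence}

\begin{thm}\label{main}
Let $G$ have the fixed type, let $\ell\nmid pN$, and let $\Lambda$ be a $\Zl$-algebra. There is a $\Lambda$-linear equivalence $\R$ from $\mathfrak{U}_\Lambda(G)$ to the category of right $\cS\otimes_A\Lambda$-modules, with $\R(\pi)1_J\simeq\R_J(\pi_J)$. In particular $\R(\pi)1_\emptyset=\pi^{K_\emptyset}$.

A representation $\pi\in\mathfrak{U}_{\Ql}(G)$ of finite length is integral if and only if $\R(\pi)$ has a stable lattice. In this case $\R(r_\ell(\pi))$ is the semisimplified reduction of such a lattice.
\end{thm}

\begin{proof}
It suffices to construct the equivalence for $\Lambda=\Zl$ and then pass to objects with an action of $\Lambda$.

Let $E$ be a right $\cS\otimes\Zl$-module. It gives $\cS_J\otimes\Zl$-modules $E_J=E1_J$. For an arrow $f:J'\to J$ with class $\omega\in\Omega$, the action of $\omega^{-1}$ is an isomorphism $E_{J'}\to E_Jf(1_{J'})$ of $\cS_{J'}\otimes\Zl$-modules. These isomorphisms are compatible with composition, and they are the identity for inner arrows. Conversely, every family with these properties comes from a module, uniquely up to unique isomorphism. Indeed, each word $x\in\bigcup_J\cW_J$ lies in $\cW_J$ for a smallest $J$, so the inclusions identify all the spaces $E_J1_x$ consistently. The relations of $\cS$ then hold on their direct sum over $x$.

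Now let $(V_J,\theta_f)$ be a diagram of strictly unipotent modules, and put $E_J=\R_J(V_J)$. Adjunction and $c_f$ give isomorphisms of $\cS_{J'}\otimes\Zl$-modules
\[\R_{J'}(r_fV_J)=\bigoplus_{x\in\cW_{J'}}\Hom_{G_J}(i_f\I_{J'}(x),V_J)\simeq\R_J(V_J)f(1_{J'}),\]
natural in $V_J$. The module $r_fV_J$ is strictly unipotent. So, by Theorem \ref{finite}, giving $\theta_f$ is the same as giving an isomorphism $E_{J'}\to E_Jf(1_{J'})$. By the second property in Theorem \ref{coherent}, the two conditions on compositions correspond. For an inner arrow, the map on $E_J$ is $\varphi\mapsto\theta_f\varphi c_f^{-1}$. By the third property, this is the identity if and only if $\theta_f$ is the action of $n$. Thus diagrams of strictly unipotent modules are equivalent to $\cS\otimes\Zl$-modules, and Theorem \ref{diagrams} gives the equivalence $\R$.

If $L$ is an admissible stable lattice in $\pi$, then $\R(L)$ is a stable lattice in $\R(\pi)$ and $\R(L\otimes\Fl)=\R(L)\otimes\Fl$. Conversely, a stable lattice in $\R(\pi)$ corresponds to a finitely generated subrepresentation $L$ which spans $\pi$. The largest $\Ql$-subspace of $L$ is a subrepresentation killed by $\R$, so it is zero. By \cite[II.4]{Vig96}, $\pi$ and the generators of $L$ are defined over a finite extension of $\mathbb{Q}_\ell$. Over a complete discrete valuation ring, a submodule of a finite dimensional vector space which contains no line is finitely generated. Hence $L$ is admissible.
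\end{proof}

By Vign\'eras \cite{Vig01}, an irreducible level zero representation $\pi$ is cuspidal if and only if $\pi_J=0$ for all non-maximal $J\in\cJ$. So cuspidality can be read from the dimension vector of $\R(\pi)$.

\section{Parabolically induced representations}

\subsection{A uniform bound}\label{boundsec}
Let $Q$ be a parabolic subgroup of $G$ with Levi factor $M$, and let $\tau$ be an irreducible cuspidal representation of $M$ of level zero, over $\Ql$ or $\Fl$. Due to Morris \cite{Mor} and Vign\'eras \cite{Vig01}, we have $\tau=\ind_{M_z}^M(\widetilde\sigma)$. Here $M_z$ is the stabiliser of a vertex $z$ of the reduced building of $M$, and $\widetilde\sigma$ is irreducible. The restriction of $\widetilde\sigma$ to the parahoric subgroup $M_{z,0}$ is a sum of conjugates of an irreducible cuspidal representation $\sigma$ of the reductive quotient. The parahoric restriction of $\tau$ is $\widetilde\sigma$ at $z$, and it is zero at the facets not conjugate to $z$.

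Let $Z_M$ be the lattice obtained by evaluating the cocharacters of the split centre of $M$ at a uniformiser. The Kottwitz homomorphism embeds $M_z/M_{z,0}$ in the Frobenius invariants of the inertia coinvariants of $\pi_1(M)$. The image of $Z_M$ has bounded index there. Hence $[M_z:Z_MM_{z,0}]$ is bounded, and so is the length of $\widetilde\sigma$ over $M_{z,0}$.

\begin{lemma}\label{bound}
There is a bounded integer $d$ with the following property. If $\sigma$ is strictly unipotent, then so is $i_Q^G(\tau)$, and $\dim\R(i_Q^G(\tau))\leqslant d$. Every irreducible unipotent representation, $\ell$-adic or $\ell$-modular, embeds in such an $i_Q^G(\tau)$.
\end{lemma}

\begin{proof}
As in \cite[\S6.3]{Kur}, Mackey theory gives
\begin{equation}\label{mackey}
i_Q^G(\tau)_J\simeq\bigoplus_{g\in Q\backslash G/K_J}\Ind_{(Q^g\cap K_J)K_J^+}^{K_J}\big((\tau^g)^{M^g\cap K_J^+}\big),
\end{equation}
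where $M$ contains the maximal split torus and the representatives $g$ normalise this torus. The number of terms is at most the order of the Weyl group. Each term is Harish-Chandra induced from a parahoric restriction of $\tau^g$. Thus $i_Q^G(\tau)_J$ is a sum of a bounded number of modules $i_f(\sigma')$, with $f:J'\to J$ an inclusion and $\sigma'$ conjugate to $\sigma$.

Suppose $\sigma$ is strictly unipotent. Then so are these modules. Moreover $\sigma'$ is a quotient of some $\I_{J'}(x)$ with $x\in\cW_{J'}$, after extension of scalars. By Theorem \ref{coherent}, $i_f(\sigma')$ is then a quotient of $\I_J(x)$. So $\dim\R_J(i_f(\sigma'))$ is at most the rank of $\cS_J$. Parabolic induction preserves the level \cite[II.5.12]{Vig96}, and the first assertion follows.

An irreducible unipotent representation embeds in some $i_Q^G(\tau)$ with $\tau$ irreducible cuspidal, necessarily of level zero. By \eqref{mackey} and Section \ref{finitenot}, $\sigma$ is strictly unipotent.
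\end{proof}

\subsection{First order properties}\label{firstorder}
A \emph{formula} will mean a first order formula in the language of rings, with the additional relation $\val(a)\leqslant\val(b)$. By Robinson \cite{Rob}, the theory of algebraically closed, non-trivially valued fields eliminates quantifiers in this language. So each formula is equivalent in $\Ql$, for all $\ell$ at once, to a Boolean combination of conditions $\val(g)\leqslant\val(h)$, where $g$ and $h$ are polynomials over $\mathbb{Z}$ in the free variables.

\begin{lemma}\label{transfer}
Let $\varphi$ be a formula in one free variable and let $e\geqslant1$. There exists $\ell_0$ such that the truth of $\varphi(q)$ in $\Ql$ is the same for all $\ell>\ell_0$ and all integers $q\geqslant2$ of order $e$ modulo $\ell$.
\end{lemma}

\begin{proof}
Eliminate quantifiers. Write each non-zero polynomial which occurs as $g=\Phi_e^ag'$, where $\Phi_e$ is the cyclotomic polynomial and $g'$ is prime to it. Take $\ell_0$ larger than the absolute values of the resultants of $\Phi_e$ with the polynomials $g'$. As $\ell$ divides $\Phi_e(q)$, it does not divide $g'(q)$. Hence $\val(g(q))=a\val(\Phi_e(q))$, with $0<\val(\Phi_e(q))<\infty$. Each condition is therefore decided by the exponents $a$.
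\end{proof}

\begin{lemma}\label{count}
For each formula there is an integer $b$ such that the following hold, for all $\ell$ and all values of the parameters. If the formula defines a subset of $\Ql^{\,m}$, then this subset has at most $b$ elements or has the cardinality of the continuum. If it defines the preimage in $\Zl^{\,m}$ of a subset of $\Fl^{\,m}$, then this subset has at most $b$ elements or is countably infinite.
\end{lemma}

\begin{proof}
By taking projections, we may assume that $m=1$. Eliminate quantifiers, and let $Z$ be the set of zeros of the non-zero polynomials which occur. Its size is bounded in terms of the formula. The valuations of these polynomials are locally constant outside $Z$. So the set defined either lies in $Z$ or contains a ball. The valuations are also constant on the union of the residue classes in $\Zl$ which do not meet $Z$. This gives the second assertion.
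\end{proof}

Fix a finite presentation of $\cS$. An $\cS\otimes\Ql$-module of dimension at most $d$ is a tuple of matrices satisfying fixed polynomial equations with coefficients in $\mathbb{Z}[q]$. An $\cS\otimes\Fl$-module is given by a tuple of integral matrices satisfying these equations modulo the maximal ideal. Submodules and homomorphisms are also given by matrices of bounded size. Hence each of the following is expressed by a formula in the matrix entries and $q$, independent of $G$ and $\ell$: simplicity, isomorphism, the value of the dimension vector, the existence of a stable lattice, the multiplicity of a simple module in a reduction, and its multiplicity in a socle layer.

\subsection{The unramified principal series}
Fix a based root datum with an automorphism $\phi$ of finite order. The unramified groups $G$ attached to it have the same type. Let $B$ be the Borel subgroup given by the base. Fix homomorphisms $\epsilon:Y^\phi\to\{\pm1\}$ and $\mu:Y^\phi\to\mathbb{Z}$. They define an unramified $\ell$-modular character $\chi=\epsilon q^\mu$ of $B$, and we write $\Ind_B^G(\chi)$ for its unnormalised induction.

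\begin{thm}\label{principal}
For each $e\geqslant1$, there exists $\ell_0$ with the following property. Let $(G,\ell)$ and $(G',\ell')$ be two pairs as above, with $\ell,\ell'>\ell_0$, such that $q$ and $q'$ have order $e$ modulo $\ell$ and $\ell'$ respectively. Then there is a bijection between the isomorphism classes of irreducible subquotients of $\Ind_B^G(\chi)$ and of $\Ind_{B'}^{G'}(\chi')$. It preserves cuspidality, the dimension of the Iwahori fixed vectors, and the multiplicity in each layer of the socle filtration.
\end{thm}

\begin{proof}
Let $\pi=\Ind_B^G(\chi)$ and $E=\R(\pi)$. By Lemma \ref{bound}, $\dim E\leqslant d$. So there are only finitely many possibilities for the dimension vectors of the composition factors together with their multiplicities in the socle layers. By Lemma \ref{transfer}, it suffices to characterise $E$ up to isomorphism by a formula in $q$.

By \eqref{mackey}, $\pi_J$ is a sum of copies of $\Fl[G_J/B_J]$. Hence, for all $J$, multiplication is an isomorphism
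\begin{equation}\label{gen}
E1_\emptyset\otimes_{1_\emptyset\cS_J1_\emptyset}1_\emptyset\cS_J\longrightarrow E1_J.
\end{equation}
This is a first order condition. A module satisfying it is determined by $E1_\emptyset$ with the actions of $\Omega$ and of the algebras $1_\emptyset\cS_J1_\emptyset$. Indeed, an isomorphism between these data extends uniquely to each $E1_J$ by \eqref{gen}, and uniqueness makes the extensions compatible with all arrows.

By Theorem \ref{finite}, $1_\emptyset\cS_J1_\emptyset\otimes\Zl$ is the Hecke algebra $\End_{G_J}(\Zl[G_J/B_J])$. By the first property in Theorem \ref{coherent}, these algebras and $\Omega$ act on $E1_\emptyset=\pi^{K_\emptyset}$ in the usual way. The algebras are generated by the standard elements $t_J$ attached to the single $\phi$-orbits $J\in\cJ$. In the basis of $\pi^{K_\emptyset}$ given by the Iwasawa decomposition, the matrices of the $t_J$ and of the elements of $\Omega$ have entries which are fixed Laurent polynomials in $q$.

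It remains to define $t_J$ by a formula. Exactly two simple $\cS_J\otimes\Ql$-modules are not killed by $1_\emptyset$. They correspond to the trivial and Steinberg representations of $G_J$. For $s\in J$, the character of $\I_J(s)$ is $R_1-R_s$ by \eqref{char}. So $1_s$ kills the first module but not the second. The element $t_J$ is the unique element of $1_\emptyset\cS_J1_\emptyset\otimes\Zl$ which acts as $q^{l(w_J)}1_\emptyset$ on the first module and as $-1_\emptyset$ on the second.
\end{proof}

\section{Decomposition matrices}
Join a row of the unipotent decomposition matrix to a column if the corresponding entry is non-zero. We call the connected components of this graph the \emph{components} of the matrix.

To bound them we use two further results. Due to Dat--Helm--Kurinczuk--Moss \cite{DHKM}, an irreducible $\ell$-adic representation is integral if and only if its supercuspidal support is integral. Fargues--Scholze \cite[Theorem I.9.6 and Chapter IX]{FS} attach a semisimple Langlands parameter $\varphi_\pi$ to each irreducible $\ell$-adic or $\ell$-modular representation $\pi$. This is compatible with twisting by characters and with passing to subquotients of parabolically induced representations. It is defined by integral elements of the Bernstein centre, so it is also compatible with reduction modulo-$\ell$.

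\begin{lemma}\label{components}
The number of columns in a component is bounded.
\end{lemma}

\begin{proof}
By Lemma \ref{bound}, each row $\pi$ embeds in some $i_Q^G(\tau\chi)$, where $\chi$ is unramified, $\tau$ is trivial on $Z_M$, and $\sigma$ is unipotent. Up to conjugacy, the number of triples $(M,z,\sigma)$ is bounded. Each gives at most $[M_z:Z_MM_{z,0}]$ representations $\tau$. These are integral, as $\widetilde\sigma$ has finite image. Since $\pi$ is integral, so is $\chi$.

Fix a faithful representation $\rho$ over $\mathbb{Z}$ of the finite Galois form of the $L$-group. Its dimension $m$ is bounded. Let $\mathrm{frob}$ be a Frobenius element of the Weil group. The eigenvalues of $\rho(\varphi_\pi(\mathrm{frob}))$ are units, and their reductions are the same for all rows in a component.

We have $\varphi_\pi(\mathrm{frob})=\widehat\chi\,\varphi_\tau(\mathrm{frob})$ up to conjugacy, where $\widehat\chi$ is a $\Zl$-point of the connected centre of the $L$-group of $M$ which gives rise to $\chi$. Let $\nu$ be a weight of this torus in $\rho$. Then $\nu(\widehat\chi)$ is the quotient of an eigenvalue of $\rho(\varphi_\pi(\mathrm{frob}))$ by an eigenvalue of $\rho(\varphi_\tau(\mathrm{frob}))$. So, given the component and $\tau$, there are at most $m^{2m}$ possibilities for $r_\ell(\chi)$.

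Thus the columns of a component which has a row occur in a bounded number of representations $r_\ell(i_Q^G(\tau\chi))$. By Theorem \ref{main} and Lemma \ref{bound}, each of these has length at most $d$. A component with no row is a single column.
\end{proof}

\begin{thm}\label{generic}
Fix a type and $e\geqslant1$. There exists $\ell_0$ with the following property. Let $G$ and $G'$ have this type, and let $\ell,\ell'>\ell_0$ be such that $q$ and $q'$ have order $e$ modulo $\ell$ and $\ell'$ respectively. Then there are bijections between the rows, and between the columns, of the unipotent decomposition matrices of $(G,\ell)$ and $(G',\ell')$ which preserve all entries. They also preserve cuspidality and the dimension of the Iwahori fixed vectors.
\end{thm}

\begin{proof}
Take $\ell_0\geqslant N$. By Theorem \ref{main} and Lemmas \ref{strict} and \ref{bound}, the matrix is the decomposition matrix of $\cS\otimes\Zl$, and all simple modules over $\Ql$ and $\Fl$ have dimension at most $d$. A simple module is determined by the traces of the monomials of length at most $2d^2$ in the generators. So the rows and the columns are definable subsets of powers of $\Ql$ and of $\Fl$ respectively. By Lemma \ref{components}, lying in the same component is expressed by a formula.

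We define the \emph{shape} of a component to be the following data, up to reordering its columns. Firstly, we record the dimension vectors of the columns. Secondly, for each dimension vector and each possible list of entries in these columns, we record the cardinality of the set of rows having that dimension vector and those entries. The matrix, with its dimension vectors, is determined up to reindexing by the number of components of each shape.

The number of columns in a component, the entries and the dimension vectors are all bounded. By Lemma \ref{count}, each cardinality in a shape is either bounded or that of the continuum. So only finitely many shapes occur as $G$ and $\ell$ vary, and having a given shape is expressed by a formula. Apply Lemma \ref{count} again, to the set of columns lying in components of a given shape. It shows that the number of these components is either bounded or countably infinite.

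Hence the matrix and its dimension vectors are determined by the truth values at $q$ of finitely many formulas, which depend only on the type. By Lemma \ref{transfer}, for large $\ell$ these values depend only on $e$.
\end{proof}

\end{document}
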